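\documentclass{amsart}

\usepackage{amssymb}
\usepackage{tikz-cd}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{introfun}{Theorem \ref{thm:functors}}
\newtheorem*{introcat}{Theorem \ref{thm:theories}}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Spc}{\mathcal{S}}
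\newcommand{\Th}{\mathsf{Th}}
\newcommand{\Comon}{\mathsf{Comon}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\der}{\partial}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Polynomial comonads and Goodwillie towers]{A classification of Goodwillie towers of functors and of categories by polynomial comonads}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P65, 18F50, 55P42}

\begin{abstract}
We show that the Taylor towers of functors between pointed compactly generated $\infty$-categories, and their composition, are completely described by the stable case. The $n$-excisive functors from $\C$ to $\D$ are equivalent to bicomodules over the comonads $P_n(\Sigma^\infty\Omega^\infty)$ of $\D$ and $\C$, and composition corresponds to the cotensor product. We also determine which comonads occur. Every $n$-excisive comonad on a compactly generated stable $\infty$-category whose linear part is the identity comes from a unique $n$-excisive $\infty$-category in the sense of Heuts. Both results extend to unpointed $\infty$-categories with compact terminal object, for which we obtain Goodwillie towers as well.
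\end{abstract}

\maketitle

\section*{Introduction}

This paper identifies the algebraic structure that governs Taylor towers and their composition. Let $F:\C\to\D$ be a functor between pointed compactly generated $\infty$-categories that preserves the zero object and filtered colimits. Goodwillie's calculus \cite{goodwillie,HA} gives a \emph{Taylor tower}
\[ F\to\dots\to P_nF\to P_{n-1}F\to\dots\to P_0F=* \]
whose layers are described by the derivatives $\der_kF$. We write $\Exc_n(\C,\D)$ for the $\infty$-category of those $F$ that are $n$-excisive. These can be composed like truncated power series, by the rule
\[ F\odot G:=P_n(FG). \]

For functors from spectra to spectra, Ching \cite{ching} computed the effect of this operation on derivatives and raised the corresponding problem for whole towers. His chain rule was extended to spaces by Arone and Ching \cite{AC1}, and to general $\infty$-categories by Blans and Blom \cite{BB}. In that theory a category is represented by the operad $\der_*\id_\C$ and a functor by the bimodule $\der_*F$. Information is lost at both levels. The bimodule does not determine the extensions in the Taylor tower. The operad does not determine the \emph{Goodwillie tower} $\{\PP_n\C\}$ of the category, constructed by Heuts \cite{heuts}: based spaces and spectral Lie algebras have the same operad and different towers.

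We give a description in which nothing is lost. A category is represented by
\[ K_\C:=P_n(\Sigma^\infty\Omega^\infty)\in\Exc_n(\Sp\C,\Sp\C). \]
This is a coalgebra for $\odot$, which we call an \emph{$n$-excisive comonad}. It is \emph{unipotent}, meaning that the counit induces an equivalence $P_1K_\C\simeq\id$. In the pointed case our two main results are as follows.

\begin{introfun}
The functor $U(F)=P_n(\Sigma^\infty F\Omega^\infty)$ is an equivalence from $\Exc_n(\C,\D)$ to the $\infty$-category of $(K_\D,K_\C)$-bicomodules in $\Exc_n(\Sp\C,\Sp\D)$. It takes composition to the cotensor product, which is a finite limit.
\end{introfun}

\begin{introcat}
Let $\A$ be a compactly generated stable $\infty$-category. Then $\C\mapsto K_\C$ is an equivalence from the $\infty$-category of $n$-excisive $\infty$-categories with stabilization $\A$ to the $\infty$-category of unipotent $n$-excisive comonads on $\A$.
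\end{introcat}

These are analogues of Lie's second and third theorems: morphisms of the infinitesimal invariant integrate uniquely, and every value of the invariant is realized. Together they show that the polynomial part of unstable calculus, including its objects, can be rebuilt from the composition of functors between stable categories.

The inverse in Theorem \ref{thm:theories} is explicit, and gives a direct construction of $\PP_n\C$. It also applies to unpointed categories, such as unbased spaces or spaces over a finite complex, which are outside the scope of \cite{heuts}. We draw two further consequences. First, $\PP_n\C$ is a complete invariant of $\C$ up to arbitrary functors that are invertible to order $n$ (Corollary \ref{cor:inverse}). Second, there is a duality between polynomial monads and coaugmented polynomial comonads that needs no splitting of Taylor towers (Corollary \ref{cor:monads}).

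The closest earlier results are the following. Arone and Ching \cite{AC2} classify polynomial functors of spaces and spectra by the coaction of a comonad on their derivatives, and an extension to other categories is announced in \cite{BB}. Other classifications of spectrum-valued functors are due to Glasman \cite{glasman} and Malin \cite{malin}. Heuts \cite{heuts} classifies Goodwillie towers of pointed categories inductively: he fixes a stable operad and describes the extensions of each stage to the next by Tate constructions. Theorem \ref{thm:theories} replaces this induction by a single algebraic structure. The cobar formula for $P_n(FG)$ that we start from is due to Arone and Ching \cite[\S16]{AC1}, following Arone and Kankaanrinta \cite{AK}. What is new here is that \emph{every} bicomodule and \emph{every} unipotent comonad is realized, in a unique way. All our statements concern the towers themselves, and we make no claim about their convergence.

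\subsection*{Outline of the paper}
Section \ref{sec:prelims} contains the definitions and the general form of the two theorems. In \S\ref{sec:cobar} we use the stable chain rule to show that the cobar resolution is finite, and in \S\ref{sec:functors} we deduce Theorem \ref{thm:functors}. In \S\ref{sec:construction} we build a homotopy theory from a comonad. The main difficulty is to show that it has enough objects. Theorem \ref{thm:theories} is proved in \S\ref{sec:theories} and its consequences in \S\ref{sec:consequences}. Two general facts about composites and comodules are proved in \S\ref{sec:basic}.

\section{Preliminaries}\label{sec:prelims}

In this section we fix notation, state the results that we quote, and formulate the main theorems. From now on `category' means $\infty$-category, and $n\geq1$.

\begin{definition}
A \emph{homotopy theory} is a compactly generated category whose terminal object $*$ is compact. We write $\C^\omega$ for the compact objects of $\C$ and $\C_*$ for the pointed objects. Functors between homotopy theories are always assumed to be \emph{finitary} (they preserve filtered colimits) and \emph{reduced} (they preserve $*$). Such a functor is a \emph{morphism} if it preserves all colimits and compact objects, so that it has a finitary right adjoint. Homotopy theories and morphisms form a category $\Th$.
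\end{definition}

\begin{definition}[Taylor tower]
For a finite set $I$, let $I*X$ be the colimit of $I$ copies of the map $X\to*$ glued along $X$. When $I$ has two elements this is the unreduced suspension $SX$. Put
\[ T_nF(X):=\lim_{\emptyset\neq I\subseteq\{0,\dots,n\}}F(I*X),\qquad P_nF:=\colim_kT_n^kF. \]
Then $P_n$ is a localization onto the category $\Exc_n(\C,\D)$ of $n$-excisive functors. It preserves finite limits and sequential colimits, and inverts $F\to T_nF$ \cite[\S6.1.1]{HA}. A map inverted by $P_n$ is a \emph{$P_n$-equivalence}. The formula shows that $P_n$ commutes with precomposition by functors that preserve pushouts, and with postcomposition by left exact functors.
\end{definition}

The next result is \cite[6.1]{ching} for spectra, and is well known in the pointed case. We give a proof in \S\ref{sec:basic}.

\begin{proposition}\label{prop:compose}
Composition of functors preserves $P_n$-equivalences in each variable.
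\end{proposition}

It follows \cite[2.2.1.9]{HA} that $F\odot G:=P_n(FG)$ makes $\Exc_n(\C,\C)$ a monoidal category, and makes $\Exc_n(\C,\D)$ a bimodule category over $\Exc_n(\D,\D)$ and $\Exc_n(\C,\C)$. The truncations $P_{n-1}$ respect these structures. For an $n$-excisive endofunctor $K$, the notation $K^i$ means the $i$-fold $\odot$-power.

\begin{definition}[Linearization]
A homotopy theory is \emph{affine} if it has the form $\V=\A_{/L}$, with $\A$ stable and $L$ compact. In this case $\V_*\simeq\A$, and a square in $\V$ is a pushout if and only if it is a pullback. The \emph{linearization} of $\C$ is
\[ \Lin\C:=(\Sp\C)_{/L},\qquad L=\Sigma^\infty_+(*). \]
The functor $\Sigma^\infty_+$ lifts to a morphism $\lambda:\C\to\Lin\C$, with right adjoint
\[ \rho(Y\to L)=\Omega^\infty Y\times_{\Omega^\infty L}*. \]
On pointed objects $\lambda$ and $\rho$ become $\Sigma^\infty$ and $\Omega^\infty$. If $\C$ is pointed, then $\Lin\C=\Sp\C$. If $\C$ is affine, then $\lambda$ is an equivalence. We write $\Th(\V)$ for the full subcategory of $\Th_{/\V}$ on the morphisms $\C\to\V$ that induce an equivalence $\Lin\C\simeq\V$.
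\end{definition}

\begin{definition}[Derivatives]
A functor $F:\C\to\D$ induces $F_*:\C_*\to\D_*$. The derivative $\der_kF:(\Sp\C)^k\to\Sp\D$ is the multilinearized $k$th cross-effect of $F_*$. The construction $F\mapsto\der_kF$ preserves finite limits and takes values in a stable category.
\end{definition}

\begin{recollection}\label{rec:calculus}
We quote three results from calculus. The first two are due to Goodwillie \cite{goodwillie}, and in this generality to Lurie \cite[\S\S6.1--6.2]{HA}.
\begin{enumerate}
\item For $k\geq1$ there is a natural pullback $P_kF\simeq P_{k-1}F\times_{R}*$ in which $R$ is $k$-homogeneous.
\item If $\C$ and $\D$ are pointed, then $H\mapsto\Omega^\infty H\Sigma^\infty$ is an equivalence from the $k$-homogeneous functors $\Sp\C\to\Sp\D$ to the $k$-homogeneous functors $\C\to\D$. On these functors $\der_k$ is conservative.
\item (The chain rule.) Let $G:\B\to\V$ and $F:\V\to\E$ be functors with $\V$ affine. There is an equivalence, natural in $F$ and $G$,
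\[ \der_k(FG)\simeq\bigoplus_\pi\der_{|\pi|}F\circ(\der_{|b|}G)_{b\in\pi}, \]
where $\pi$ runs over the partitions of $\{1,\dots,k\}$.
\end{enumerate}
For spectra, (3) is the main theorem of \cite{ching}. In general it is the chain rule of \cite{BB} for $F_*$ and $G_*$, whose middle category $\V_*$ is stable.
\end{recollection}

\begin{lemma}\label{lem:detect}
A map $F\to F'$ is a $P_n$-equivalence if and only if it induces an equivalence on $\der_k$ for all $k\leq n$.
\end{lemma}
\begin{proof}
In the pointed case this follows by induction from \ref{rec:calculus}(1) and (2). In general $(P_nF)_*\simeq P_n(F_*)$, so it suffices to show that equivalences between $n$-excisive functors are detected on pointed objects. This holds because such a functor satisfies $F\simeq T_nF$, and $I*X$ admits a base point when $I\neq\emptyset$.
\end{proof}

\begin{remark}\label{rem:linear}
In particular $\id\to\rho\lambda$ and $\lambda\rho\to\id$ are $P_1$-equivalences. Let $f$ be a morphism with right adjoint $g$, and let $\bar f\dashv\bar g$ be the induced adjunction on stabilizations. On pointed objects we have $P_1(gf)\simeq\Omega^\infty\bar g\bar f\Sigma^\infty$ and $P_1(fg)\simeq\Omega^\infty\bar f\bar g\Sigma^\infty$. So the unit (or counit) of $f\dashv g$ is a $P_1$-equivalence exactly when that of $\bar f\dashv\bar g$ is an equivalence.
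\end{remark}

\begin{recollection}\label{rec:comodules}
Let a monoidal category act on a category $\M$, and let $K$ be a coalgebra in it. We use the following facts, which are dual to results in \cite[\S\S4.2, 4.7]{HA}.
\begin{enumerate}
\item The forgetful functor from $K$-comodules to $\M$ creates colimits, and is comonadic with right adjoint $K\odot-$. A comodule $N$ is the limit of its cobar resolution $K^{\bullet+1}\odot N$, which is split in $\M$. Comodules can be corestricted along maps of coalgebras, and the resolution is natural for these maps.
\item Suppose a map $N\to E\odot N$ induces equivalences $\Map(E,H)\simeq\Map(N,H\odot N)$ for all $H$. Then $E$ is a coalgebra, the \emph{coendomorphism coalgebra} of $N$. The space of $K$-comodule structures on $N$ is naturally equivalent to the space of coalgebra maps $E\to K$.
\item (Barr--Beck.) A left adjoint $U$ is comonadic if it is conservative and every $U$-split cosimplicial object has a limit that $U$ preserves. A functor over $\M$ between comonadic categories is an equivalence if the induced map of comonads is an equivalence.
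\end{enumerate}
\end{recollection}

\begin{definition}[The comonad of a homotopy theory]\label{def:K}
Let $\V$ be affine. An \emph{$n$-excisive comonad} on $\V$ is a coalgebra in $(\Exc_n(\V,\V),\odot)$. It is \emph{unipotent} if its counit is a $P_1$-equivalence. The unipotent ones form a category $\Comon_n(\V)$.

If $f:\B\to\V$ is a morphism with right adjoint $g$, then $\Map(P_n(fg),H)\simeq\Map(f,Hf)$ for every $H\in\Exc_n(\V,\V)$. So $P_n(fg)$ is the coendomorphism coalgebra of $f$. In particular we have
\[ K_\C:=P_n(\lambda\rho)\in\Comon_n(\Lin\C). \]
The adjunction makes $\lambda$ a left and $\rho$ a right $K_\C$-comodule.
\end{definition}

\begin{definition}[After Heuts \cite{heuts}]
A morphism $f:\C\to\E$ is a \emph{weak $n$-excisive approximation} if $\id_\E$ is $n$-excisive and the unit and counit of the adjunction determined by $f$ are $P_n$-equivalences. A homotopy theory is \emph{$n$-excisive} if every weak $n$-excisive approximation out of it is an equivalence. We write $\Th_n(\V)\subseteq\Th(\V)$ for the $n$-excisive theories.
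\end{definition}

We can now state the main results in full.

\begin{theorem}[Classification of polynomial functors]\label{thm:functors}
For homotopy theories $\C$ and $\D$, the functor $U(F):=\lambda\odot F\odot\rho$ is an equivalence from $\Exc_n(\C,\D)$ to the category of $(K_\D,K_\C)$-bicomodules in $\Exc_n(\Lin\C,\Lin\D)$. For $G:\C\to\D$ and $F:\D\to\E$ there is a natural equivalence of bicomodules
\[ U(F\odot G)\simeq\Tot\big(U(F)\odot K_\D^\bullet\odot U(G)\big). \]
This limit agrees with the finite limit $\Tot_{n-1}$ and is computed on underlying functors.
\end{theorem}

\begin{theorem}[Classification of polynomial homotopy theories]\label{thm:theories}
For every affine $\V$, the construction $\C\mapsto K_\C$ is an equivalence
\[ \Th_n(\V)\simeq\Comon_n(\V), \]
with inverse the functor $\HH$ of Definition \ref{def:H}. Every homotopy theory $\C$ has a weak $n$-excisive approximation $\C\to\PP_n\C:=\HH(K_\C)$ with $n$-excisive target. For pointed $\C$ this is the approximation of Heuts.
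\end{theorem}

\begin{remark}
Compactness of the terminal object is not used in the proof of Theorem \ref{thm:functors}. That theorem therefore applies to the Taylor tower of $F$ at any base object $X$, which is the tower of $\C_{/X}\to\D_{/FX}$. The maps $Y\to X$ need not have sections.
\end{remark}

\section{The Taylor tower of $FG$ as a finite cobar construction}\label{sec:cobar}

Let $\V$ be affine and consider functors $G:\B\to\V$, $H_1,\dots,H_m:\V\to\V$ and $F:\V\to\E$. Iterating the chain rule gives a decomposition, natural in all the functors,
\begin{equation}\label{eq:chains}
\der_k(FH_m\cdots H_1G)\simeq\bigoplus_{\pi_0\leq\dots\leq\pi_m}W(\pi_0,\dots,\pi_m).
\end{equation}
The sum is over chains of partitions of $\{1,\dots,k\}$, each refining the next. The summand is a composite of the following multilinear functors:
\begin{itemize}
\item $\der_{|b|}G$, for each block $b$ of $\pi_0$;
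\item $\der_rH_i$, for each block of $\pi_i$ that is a union of $r$ blocks of $\pi_{i-1}$;
\item $\der_{|\pi_m|}F$.
\end{itemize}

In the next two lemmas $K\in\Exc_n(\V,\V)$ and $\epsilon:K\to\id$ is a $P_1$-equivalence.

\begin{lemma}\label{lem:cube}
Form the $m$-cube with initial vertex $F\odot K^m\odot G$ whose $i$th direction applies $\epsilon$ to the $i$th copy of $K$. If $m\geq n$, this cube is cartesian.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:detect} we may apply $\der_k$ with $k\leq n$. Then \eqref{eq:chains} writes the cube as a direct sum of cubes. A strictly increasing chain of partitions has at most $k-1<m$ steps, so every chain has $\pi_{i-1}=\pi_i$ for some $i$. On that summand the $i$th direction involves only $\der_1\epsilon$, and so consists of equivalences.
\end{proof}

\begin{lemma}\label{lem:square}
For $n\geq2$ and $M\in\Exc_n(\B,\V)$, the following square is a pullback:
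\[ \begin{tikzcd}
K\odot M\ar[r]\ar[d,"\epsilon"']&K\odot P_{n-1}M\ar[d,"\epsilon"]\\
M\ar[r]&P_{n-1}M.
\end{tikzcd} \]
\end{lemma}
\begin{proof}
For $k\leq n$, the fibre of $\der_k(KM)\to\der_kM$ is the sum of the terms of the chain rule for partitions with at least two blocks. These involve only the $\der_rM$ with $r<n$. So the two vertical fibres agree, and Lemma \ref{lem:detect} applies.
\end{proof}

\begin{definition}
A cosimplicial object $Z^\bullet$ is \emph{short} if, for each $m\geq n$, the $m$-cube of codegeneracies out of $Z^m$ is cartesian. Such an object is right Kan extended from $\Delta_{\leq n-1}$, so $\Tot Z^\bullet\simeq\Tot_{n-1}Z^\bullet$. The latter is a finite limit, namely that of a punctured $n$-cube \cite[1.2.4.17]{HA}.
\end{definition}

Write $Q=P_n(\rho\lambda)=\rho\lambda$, a monad on $\D$. The next proposition is a finite form of the formula of \cite[\S16]{AC1}, and the induction in its proof is the one used there.

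\begin{proposition}\label{prop:cobar}
For $G:\C\to\D$ and $F:\D\to\E$, the cosimplicial object
\[ F\odot Q^{\bullet+1}\odot G\simeq(F\odot\rho)\odot K_\D^\bullet\odot(\lambda\odot G) \]
is short, and its limit is $F\odot G$.
\end{proposition}
\begin{proof}
Its codegeneracies are given by the counit of $K_\D$, so it is short by Lemma \ref{lem:cube}. Consider the class of $F$ for which
\[ F\odot G\to\Tot_{n-1}(F\odot Q^{\bullet+1}\odot G) \]
is an equivalence. This class is closed under finite limits. It contains every functor of the form $H\lambda$, since the coaugmented cosimplicial object is then split. By Proposition \ref{prop:compose} and \ref{rec:calculus}(1), it remains to show that a $k$-homogeneous functor $R$ has this form.

We claim that the unit $R\to P_k(R\rho)\lambda$ is an equivalence. By \ref{rec:calculus}(2) we have $R_*\simeq R'\Sigma^\infty$ with $R'$ $k$-homogeneous. On pointed objects the unit $R\to R\rho\lambda$ is a section of the map
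\[ R'(\Sigma^\infty\Omega^\infty)\Sigma^\infty\to R'\Sigma^\infty \]
given by the counit. That map is a $P_k$-equivalence by the chain rule, so the claim follows from Lemma \ref{lem:detect}.
\end{proof}

\section{Proof of the classification of functors}\label{sec:functors}

We first treat the target category alone. The functor $\lambda\odot-$ does not preserve finite limits, so the Barr--Beck condition needs an argument even though the resolution is finite.

\begin{proposition}\label{prop:left}
The functor $\lambda\odot-$ is conservative, and every cosimplicial object that it splits has a limit that it preserves. Hence it is an equivalence from $\Exc_n(\B,\D)$ to the category of $K_\D$-comodules in $\Exc_n(\B,\Lin\D)$.
\end{proposition}
\begin{proof}
Write $K=K_\D$. Proposition \ref{prop:cobar} gives a natural equivalence
\begin{equation}\label{eq:left}
G\simeq\Tot_{n-1}(Q^{\bullet+1}\odot G).
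\end{equation}
Each term $Q^{m+1}\odot G=\rho\odot K^m\odot(\lambda\odot G)$ is a functor of $\lambda\odot G$. So $\lambda\odot-$ is conservative.

Now let $G^\bullet$ be a cosimplicial object such that $\lambda\odot G^\bullet$ is split, with limit $M$. Then $Q^{m+1}\odot G^\bullet$ is split for each $m$, with limit
\[ Z^m=\rho\odot K^m\odot M. \]
These limits form a cosimplicial object $Z^\bullet$ whose codegeneracies are given by the counit of $K$. By \eqref{eq:left}, $G^\bullet$ has the limit $G=\Tot_{n-1}Z^\bullet$.

Let $e:\lambda\odot G\to M$ be the comparison map. The cosimplicial map $Q^{\bullet+1}\odot G\to Z^\bullet$ is $\rho\odot K^m\odot e$ in degree $m$. By \eqref{eq:left} it is an equivalence on $\Tot_{n-1}$.

Let $k\leq n$ and suppose inductively that $\der_re$ is an equivalence for $r<k$. Let $\Phi$ be the fibre of $\der_ke$. In the chain rule for $\der_k\big((\rho\odot K^m)\odot e\big)$, every summand is an equivalence except possibly the one for the partition with a single block, which has fibre $\Phi$. So the fibres of these maps form a cosimplicial object in which every term is $\Phi$ and every codegeneracy is an equivalence. Such an object is constant, and its $\Tot_{n-1}$ is $\Phi$. Since $\der_k$ preserves finite limits, $\Phi=0$. Thus $e$ is an equivalence by Lemma \ref{lem:detect}.

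The right adjoint of $\lambda\odot-$ is composition with $\rho$, and the resulting comonad is $K\odot-$. The last statement now follows from \ref{rec:comodules}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:functors}]
Regarded as a functor to $\Exc_n(\Lin\C,\Lin\D)$, the functor $U$ has the right adjoint $M\mapsto\rho M\lambda$. The coactions on $\lambda$ and $\rho$ lift $U$ to bicomodules. By the triangle identities, the induced map of comonads is the evident equivalence $U(\rho M\lambda)\simeq K_\D\odot M\odot K_\C$. So it suffices to show that $U$ is comonadic.

Two applications of Proposition \ref{prop:cobar} express $F$ naturally as a finite limit of the functors
\[ Q^{i+1}\odot F\odot Q^{m+1}\simeq\rho\odot K_\D^i\odot U(F)\odot K_\C^m\odot\lambda. \]
Hence $U$ is conservative. Moreover, if $U(F^\bullet)$ is split, then $F^\bullet$ is a finite limit of split cosimplicial objects. It therefore has a limit $F$, and this limit is preserved by every left exact functor. The functor $-\odot\rho$ is left exact, so $F\odot\rho\simeq\Tot(F^\bullet\odot\rho)$. By Proposition \ref{prop:left} this limit is in turn preserved by $\lambda\odot-$. Thus $U$ is comonadic.

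Finally, apply the equivalence $U$ to the resolution of $F\odot G$ in Proposition \ref{prop:cobar}. The result is the cobar construction $U(F)\odot K_\D^\bullet\odot U(G)$, which is therefore short with limit $U(F\odot G)$ in bicomodules. The same holds for the underlying functors, by Proposition \ref{prop:cobar} applied to $\lambda\odot F$ and $G\odot\rho$.
\end{proof}

\section{The homotopy theory associated to a comonad}\label{sec:construction}

Fix an affine theory $\V=\A_{/L}$ and an $n$-excisive comonad $K$ on it. The comultiplication of $K$ lands in $P_n(KK)$ and not in $KK$, so $K$ does not have coalgebras in $\V$ in the usual sense. We deal with this by replacing objects of $\V$ with linear functors.

\begin{definition}
Let $\J$ be the category of presheaves of spaces on the poset $\{0<1\}$. The presheaf represented by $1$ is terminal, and we write $x$ for the one represented by $0$. For an object $b$ of a homotopy theory $\B$, let $j_b:\J\to\B$ be the colimit-preserving functor that takes $x\to*$ to $b\to*$. It is left Kan extended from the representables, so for every reduced functor $M:\J\to\B$ we have
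\begin{equation}\label{eq:yoneda}
\Map(j_b,M)\simeq\Map(b,M(x)).
\end{equation}
Put $\M_n:=\Exc_n(\J,\V)$. The functors $j_X$, for $X\in\V$, are $1$-excisive. By \eqref{eq:yoneda} they define a fully faithful left adjoint $j:\V\to\M_n$, and
\[ \Map(j_X,K^m\odot j_Y)\simeq\Map(X,K^m(Y)). \]
\end{definition}

\begin{definition}\label{def:H}
Let $\HH(K)^\omega$ be the category of $K$-comodules in $\M_n$ whose underlying object has the form $j_X$ with $X$ compact. Put $\HH(K):=\Ind(\HH(K)^\omega)$. Let $u:\HH(K)\to\V$ be the finitary functor that sends such a comodule to $X$.
\end{definition}

Thus a compact object of $\HH(K)$ is a compact object $X$ with a coaction $X\to K(X)$ whose coherences take place in the objects $P_n(K\cdots K)(X)$. The following lemma, proved in \S\ref{sec:basic}, lets us move such structures between categories.

\begin{lemma}\label{lem:transport}
Let $\Psi:\M\to\M'$ be a functor of left module categories over a monoidal category, let $K$ be a coalgebra, and let $N\in\M$. Suppose that
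\[ \Psi:\Map(N,K^m\odot N)\to\Map(\Psi N,K^m\odot\Psi N) \]
is an equivalence for all $m\geq0$. Then $\Psi$ induces an equivalence between the spaces of $K$-comodule structures on $N$ and on $\Psi N$.
\end{lemma}

\begin{proposition}\label{prop:adjunction}
The category $\HH(K)$ is a homotopy theory and $u$ is a morphism. The functor $\HH$, from $n$-excisive comonads on $\V$ to $\Th_{/\V}$, has a left adjoint. This takes a morphism $f:\B\to\V$ with right adjoint $g$ to $P_n(fg)$.
\end{proposition}
\begin{proof}
Colimits of comodules are created in $\M_n$, and $j$ preserves colimits. So $\HH(K)^\omega$ has finite colimits and is idempotent complete, and on it $u$ is conservative and right exact. The spaces $\Map(X,K^m(*))$ are contractible. Lemma \ref{lem:transport}, with $\M'$ the terminal category, therefore gives $j_*$ a unique comodule structure. The cobar resolution shows that this comodule is terminal in $\HH(K)^\omega$. This proves the first statement. Corestriction makes $\HH$ a functor.

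Given $f:\B\to\V$, consider the functor
\[ \Psi:\Exc_n(\B,\V)\to\Fun(\B^\omega,\M_n),\qquad\Psi(F)(b)=Fj_b. \]
Precomposition with $j_b$ commutes with $P_n$, so $\Psi$ is a functor of $\Exc_n(\V,\V)$-module categories. We have $\Psi(f)(b)=j_{f(b)}$, so by \eqref{eq:yoneda} the map $\Map(f,F)\to\Map(\Psi f,\Psi F)$ is an equivalence for all $F$. By Lemma \ref{lem:transport}, comodule structures on $f$ correspond to lifts of $f:\B^\omega\to\V^\omega$ to $\HH(K)^\omega$. Every such lift preserves finite colimits and the terminal object. So lifts correspond to morphisms $\B\to\HH(K)$ over $\V$.

On the other hand, by Definition \ref{def:K} and \ref{rec:comodules}(2), comodule structures on $f$ correspond to coalgebra maps $P_n(fg)\to K$. All these correspondences are natural in $K$.
\end{proof}

For the rest of this section $K$ is unipotent. We write $v$ for the right adjoint of $u$.

\begin{lemma}\label{lem:identity}
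The identity functor of $\HH(K)$ is the limit of a short cosimplicial functor with terms $Z^m=vK^mu$. In particular it is $n$-excisive, and the unit $\id\to vu$ is a $P_1$-equivalence.
\end{lemma}
\begin{proof}
For compact objects $c$ and $c'$, the cobar resolution of $c'$ gives
\begin{equation}\label{eq:maps}
\Map(c,c')\simeq\Tot\Map_K(c,K^{\bullet+1}\odot c').
\end{equation}
The $m$th term is $\Map(uc,K^m(uc'))\simeq\Map(c,vK^muc')$. By the Yoneda lemma, the right-hand side is represented by a cosimplicial functor $Z^\bullet$ with the stated terms. Its codegeneracies come from the counit of $K$, and its coaugmentation is the unit $\id\to vu$. It is short by Lemma \ref{lem:cube}. So $\id\simeq\Tot_{n-1}Z^\bullet$ on compact objects, and hence on all objects. Each $Z^m$ is $n$-excisive. The codegeneracies are $P_1$-equivalences, so $P_1Z^\bullet$ is constant with value $vu$.
\end{proof}

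We have not yet produced any nontrivial objects of $\HH(K)$. They will be cut out of cofree comodules by means of the following limits.

\begin{lemma}\label{lem:limits}
Let $n\geq2$, and suppose a diagram of $K$-comodules in $\M_n$ has a limit $M$ in $\M_n$. Suppose that $P_{n-1}$ takes the limit cone to an \emph{absolute} limit cone, that is, one preserved by every functor. Then $M$ admits a $K$-comodule structure.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:square} to $K^m\to\id$. It writes the functor $K^m\odot-$ as a pullback of three functors, each of which preserves the given limit. So $K^m\odot-$ preserves it too. Let $I$ be the indexing category. Limit cones are right Kan extended from $I$, so the given cone satisfies the hypothesis of Lemma \ref{lem:transport} for the restriction functor $\Fun(I^\triangleleft,\M_n)\to\Fun(I,\M_n)$. The comodule structure therefore extends from the diagram to the cone.
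\end{proof}

\begin{proposition}\label{prop:existence}
For every compact $X\in\V$ there is an $r$ such that $j_{S^rX}$ admits a $K$-comodule structure.
\end{proposition}
\begin{proof}
We use induction on $n$. If $n=1$, then $K$ is the trivial coalgebra and there is nothing to prove. Let $n\geq2$ and put $\bar K=P_{n-1}K$. After suspending $X$, we may assume that $j_X$ has a $\bar K$-comodule structure in $\M_{n-1}$.

\emph{Step 1: there is a $K$-comodule $N$ in $\M_n$ with $P_{n-1}N\simeq j_X$.} For a $K$-comodule $N'$ and $M\in\M_{n-1}$, truncation gives an equivalence
\[ \Map_K(N',K\odot M)\to\Map_{\bar K}\big(P_{n-1}N',P_{n-1}(K\odot M)\big), \]
because both sides are $\Map(N',M)$. So $P_{n-1}$ is an equivalence from the full subcategory of cofree $K$-comodules on objects of $\M_{n-1}$ to the full subcategory of cofree $\bar K$-comodules. The cobar resolution of the $\bar K$-comodule $j_X$ therefore lifts to a cosimplicial $K$-comodule $Y^\bullet$ with
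\[ Y^m=K\odot P_{n-1}(K^m\odot j_X). \]

The codegeneracy cube of $Y^m$ is $K\odot P_{n-1}\mathcal{X}$, where $\mathcal{X}$ is the cube of counits with initial vertex $K^m\odot j_X$. Let $m\geq n$. By Lemma \ref{lem:cube} the cubes $\mathcal{X}$ and $K\odot\mathcal{X}$ are cartesian, and so is $P_{n-1}\mathcal{X}$. The square of Lemma \ref{lem:square} becomes a pushout on derivatives, so $K\odot P_{n-1}\mathcal{X}$ is cartesian as well.

Thus $Y^\bullet$ is short in $\M_n$, and its limit $N$ is preserved by $P_{n-1}$. The cosimplicial object $P_{n-1}Y^\bullet$ is split, with limit $j_X$. By Lemma \ref{lem:limits}, $N$ is a $K$-comodule.

\emph{Step 2: after further suspension, $N\to j_X$ has a section.} Give $y=Sx\in\J$ one of its poles as base point. Under $\V_*\simeq\A$, the object $j_X(y)=SX$ corresponds to a compact object $E$, namely the cofibre of $X\to L$. Since $P_1N\simeq j_X$, the map
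\[ \colim_r\Omega^rN_*(\Sigma^ry)\to E \]
is an equivalence in $\A$. By compactness it has a section at a finite stage. So $N(S^rx)\to S^rX$ has a section for some $r$.

Precomposition with $j_{S^rx}:\J\to\J$ commutes with $P_{n-1}$, preserves $K$-comodules, and takes $j_X$ to $j_{S^rX}$. We replace $N$ by $Nj_{S^rx}$ and $X$ by $S^rX$. Now $N(x)\to X$ has a section, and by \eqref{eq:yoneda} so does $N\to j_X$.

\emph{Step 3: removing the top layer.} As functors to $\A$ we now have $N\simeq j_X\oplus D$, where $D$ is $n$-homogeneous. Let $W\in\M_n$ be the functor $L\oplus D$ with its projection to $L$. The projection $N\to D$ defines a map $N\to W$, whose pullback along the zero section $*\to W$ is $j_X$.

Since $P_{n-1}W\simeq*$, Lemma \ref{lem:square} shows that $K\odot W\to W$ is an equivalence. So $N\to W\leftarrow*$ underlies the diagram of $K$-comodules
\[ N\to K\odot W\leftarrow K\odot*. \]
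After applying $P_{n-1}$, two parallel sides of the pullback square are equivalences, so it is an absolute pullback. By Lemma \ref{lem:limits}, $j_X$ admits a $K$-comodule structure.
\end{proof}

\begin{corollary}\label{cor:lin}
The morphism $u$ induces an equivalence $\Lin\HH(K)\simeq\V$.
\end{corollary}
\begin{proof}
Since $u$ preserves $*$, it suffices to show that $\bar u:\Sp\HH(K)\to\A$ is an equivalence. It is fully faithful by Lemma \ref{lem:identity} and Remark \ref{rem:linear}, so its image is closed under colimits and desuspension. The image contains $L$. Given a compact $E\in\A$, apply Proposition \ref{prop:existence} to the projection $L\oplus E\to L$. This shows that the image contains $L\oplus\Sigma^rE$ for some $r$, and hence contains $E$.
\end{proof}

\section{Proof of the classification of homotopy theories}\label{sec:theories}

By Corollary \ref{cor:lin}, Proposition \ref{prop:adjunction} restricts to an adjunction between $\Th(\V)$ and $\Comon_n(\V)$, with left adjoint $\C\mapsto K_\C$. We first show that its counit is an equivalence.

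\begin{proposition}\label{prop:counit}
For unipotent $K$, the counit $\phi:K_{\HH(K)}\to K$ is an equivalence.
\end{proposition}
\begin{proof}
Write $\C=\HH(K)$ and $K'=K_\C$, and identify $u,v$ with $\lambda,\rho$. The unit $\C\to\HH(K')$ takes a compact object $c$ to the $K'$-comodule $\tilde c=\lambda j_c$. By the triangle identity, the corestriction of $\tilde c$ along $\phi$ is $c$. The functor $j_c$ is $n$-excisive because $\id_\C$ is. So Proposition \ref{prop:left} and \eqref{eq:yoneda} give
\[ \Map_{K'}(\tilde c,\tilde c')\simeq\Map(j_c,j_{c'})\simeq\Map(c,c'). \]
Hence corestriction is fully faithful on the comodules $\tilde c$.

Now form \eqref{eq:maps} for both $K'$ and $K$, and use the naturality of the cobar resolution. We obtain a map of short cosimplicial functors
\[ \rho\phi^\bullet\lambda:\rho(K')^\bullet\lambda\to\rho K^\bullet\lambda, \]
and we have just shown that it is an equivalence on $\Tot_{n-1}$.

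The map $\der_1\phi$ is an equivalence since $\phi$ commutes with the counits. Let $2\leq k\leq n$, suppose that $\der_r\phi$ is an equivalence for $r<k$, and let $\Phi$ be the fibre of $\der_k\phi$. Let $\Phi^m$ be the fibre of $\der_k(\rho\phi^m\lambda)$. In \eqref{eq:chains} the only chains that contribute to $\Phi^m$ are those that pass from the discrete to the indiscrete partition in a single step. There are $m$ of these. So $\Phi^m\simeq\Phi^{\oplus m}$, and the $i$th codegeneracy is the projection away from the $i$th summand.

The total fibre of the codegeneracy cube of $\Phi^m$ is therefore $\Phi$ when $m=1$, and zero otherwise. As $n\geq2$, this gives $\Tot_{n-1}\Phi^\bullet\simeq\Omega\Phi$. But this limit vanishes, so $\Phi=0$. By induction and Lemma \ref{lem:detect}, $\phi$ is an equivalence.
\end{proof}

\begin{lemma}\label{lem:weak}
Let $f:\C\to\E$ be a morphism in $\Th(\V)$, with right adjoint $g$. Then $K_\C\to K_\E$ is an equivalence if and only if the unit and counit of $f\dashv g$ are $P_n$-equivalences.
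\end{lemma}
\begin{proof}
We have $\lambda_\C=\lambda_\E f$ and $\rho_\C=g\rho_\E$, and $K_\C\to K_\E$ is obtained by applying $U$ to the counit $fg\to\id$. Since $U$ is conservative, it is an equivalence exactly when the counit is a $P_n$-equivalence. In that case $f\to fgf$ is a $P_n$-equivalence by the triangle identity, and hence so is $\lambda_\C\to\lambda_\C gf$. By Proposition \ref{prop:left} the unit is then a $P_n$-equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theories}]
By Proposition \ref{prop:counit}, the functor $\HH:\Comon_n(\V)\to\Th(\V)$ is fully faithful, and each unit $\eta_\C:\C\to\HH(K_\C)$ induces an equivalence of comonads. By Lemmas \ref{lem:identity} and \ref{lem:weak}, $\eta_\C$ is a weak $n$-excisive approximation. If $\C$ is $n$-excisive, then $\eta_\C$ is an equivalence by definition. So the image of $\HH$ contains $\Th_n(\V)$.

Conversely, let $\C=\HH(K)$ and let $f:\C\to\E$ be a weak $n$-excisive approximation. By Remark \ref{rem:linear}, $f$ induces an equivalence of linearizations, so we may regard it as a morphism in $\Th(\V)$. By Lemma \ref{lem:weak}, $K_\C\to K_\E$ is an equivalence. Since $\eta_\C$ is an equivalence, naturality shows that $\eta_\E f$ is one too. In particular $\eta_\E$ is essentially surjective.

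Let $h$ be the right adjoint of $\eta_\E$. The unit $\id_\E\to h\eta_\E$ is a $P_n$-equivalence between $n$-excisive functors, and so is an equivalence. Thus $\eta_\E$ is also fully faithful. It follows that $\eta_\E$ and $f$ are equivalences, and so $\HH(K)$ is $n$-excisive.

Finally, let $\C$ be pointed. The approximation of Heuts is a weak $n$-excisive approximation $\C\to\E$ with $n$-excisive target \cite[Chapter 1]{heuts}. By the above, $\E\simeq\HH(K_\E)\simeq\HH(K_\C)$ under $\C$.
\end{proof}

\begin{example}
The compact objects of $\PP_n\Spc_*$ are the finite spectra with a coaction of $P_n(\Sigma^\infty\Omega^\infty)$ in the sense of Definition \ref{def:H}. This is a closed form of the inductively defined Tate coalgebras of \cite{heuts}. The case $n=2$ is studied in \cite{klein,nervo}.

For unbased spaces the tower begins with $\PP_1\Spc=\Sp_{/\mathbb{S}}$. The comonad is $P_n$ of the functor that takes $E\to\mathbb{S}$ to $\Sigma^\infty_+$ of the fibre of $\Omega^\infty E\to\Omega^\infty\mathbb{S}$ over $1$.
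\end{example}

\section{Towers, formal equivalences and monads}\label{sec:consequences}

We first let $n$ vary. A \emph{Goodwillie tower over $\V$} is a sequence of theories $\C_n\in\Th_n(\V)$ with equivalences $\PP_{n-1}\C_n\simeq\C_{n-1}$.

\begin{corollary}
The category of Goodwillie towers over $\V$ is equivalent to the category of unipotent coalgebras in the monoidal category $\lim_n\Exc_n(\V,\V)$ of Taylor towers.
\end{corollary}
\begin{proof}
Truncation of comodules gives a natural morphism $\HH(K)\to\HH(P_{n-1}K)$. By Proposition \ref{prop:counit} it induces an equivalence on $(n-1)$-excisive comonads, so it identifies the target with $\PP_{n-1}\HH(K)$. The equivalences of Theorem \ref{thm:theories} are therefore compatible as $n$ varies, and we pass to the limit.
\end{proof}

The definition of an $n$-excisive theory refers only to colimit-preserving functors. The next result shows that arbitrary functors give no further equivalences.

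\begin{corollary}\label{cor:inverse}
For homotopy theories $\C$ and $\D$ the following are equivalent:
\begin{enumerate}
\item $\PP_n\C\simeq\PP_n\D$;
\item there are functors $F:\C\to\D$ and $G:\D\to\C$ with $P_n(GF)\simeq P_n\id_\C$ and $P_n(FG)\simeq P_n\id_\D$;
\item there is an equivalence $\Lin\C\simeq\Lin\D$ that carries the comonad $K_\C$ to $K_\D$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{thm:theories} shows that (3) implies (1). Composing the approximations with their right adjoints shows that (1) implies (2).

Assume (2), and put $\V=\Lin\D$ and $\Lambda=\lambda_\D\odot F$. The functor
\[ \Lambda\odot-:\Exc_n(\C,\C)\to\Exc_n(\C,\V) \]
is an equivalence followed by a left adjoint, so it preserves pushouts. Apply it to $P_n$ of the pushout $S=*\amalg_{\id}*$. Pushouts in $\Exc_n(\C,\V)$ are computed pointwise and are also pullbacks. We conclude that $\Lambda\simeq T_1\Lambda$, so $\Lambda$ is $1$-excisive.

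It follows that $\Lambda\simeq\ell\lambda_\C$, where $\ell=P_1(\lambda_\D F\rho_\C)$. By Proposition \ref{prop:compose} and Remark \ref{rem:linear}, $\ell$ is an equivalence with inverse $P_1(\lambda_\C G\rho_\D)$. Now $-\odot F:\Exc_n(\D,\V)\to\Exc_n(\C,\V)$ is an equivalence of $\Exc_n(\V,\V)$-module categories that takes $\lambda_\D$ to $\ell\lambda_\C$. It identifies their coendomorphism coalgebras, which proves (3).
\end{proof}

Let $\A$ be a stable homotopy theory. A monad $T$ on $\A$ is \emph{unipotent} if its unit is a $P_1$-equivalence. A \emph{coaugmentation} of $K\in\Comon_n(\A)$ is a coalgebra map $\id\to K$. The following is an analogue of Ching's bar-cobar duality for operads \cite{ching2} in which the Taylor towers need not split.

\begin{corollary}\label{cor:monads}
The construction $T\mapsto K_{\Alg_T(\A)}$ is an equivalence from the category of unipotent $n$-excisive monads on $\A$ to the category of coaugmented objects of $\Comon_n(\A)$.
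\end{corollary}
\begin{proof}
We have $\HH(\id)=\A$. So Theorem \ref{thm:theories} identifies coaugmented comonads with morphisms $a:\A\to\E$ such that $\E$ is $n$-excisive and $a$ is an equivalence on stabilizations. If $b$ is the right adjoint of $a$, then $ba$ is a unipotent $n$-excisive monad.

Conversely, let $T$ be such a monad. The free functor $\A\to\Alg_T(\A)$ is a morphism of homotopy theories. On stabilizations its unit is an equivalence by Remark \ref{rem:linear}, and its right adjoint is conservative. So it is an equivalence on stabilizations.

Maps of monads $T\to ba$ correspond to lifts of $b$ to $\Alg_T(\A)$ \cite[\S4.7.3]{HA}. Taking left adjoints, these correspond to morphisms $\Alg_T(\A)\to\E$ under $\A$. So $T\mapsto\PP_n\Alg_T(\A)$ is left adjoint to $\E\mapsto ba$. The unit of this adjunction is the equivalence $T\to P_nT$. It remains to show that the right adjoint is conservative.

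Let $f:\E\to\E'$ be a morphism under $\A$ that induces an equivalence of monads, and let $g$ be its right adjoint. The operations $F\mapsto bFa$ and $F\mapsto gF$ commute with the layers of the Taylor tower. By \ref{rec:calculus}(2) they are equivalences on homogeneous functors, so they detect $P_n$-equivalences. The first operation shows that $\id\to gf$ is a $P_n$-equivalence. The second, with the triangle identity, shows the same for $fg\to\id$. So $f$ is a weak $n$-excisive approximation, and hence an equivalence.
\end{proof}

\begin{example}
For based spaces, the map $P_2(\Sigma^\infty\Omega^\infty)\to\id$ has no section. Its obstruction comes from the Tate diagonal and is already nonzero on $\mathbb{S}^{-1}$ \cite{klein,nervo}. So for $n\geq2$ the comonad $K_{\Spc_*}$ has no coaugmentation, and $\PP_n\Spc_*$ does not come from any unipotent monad on spectra. This is why the classification has to be stated with comonads.
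\end{example}

\section{Basic results on composites and comodules}\label{sec:basic}

We finish with the two postponed proofs. The first adapts the retraction argument of \cite[\S6]{ching}, and treats both variables at once.

\begin{proof}[Proof of Proposition \ref{prop:compose}]
Let $\Theta$ be one of the operations $F\mapsto FG$ and $F\mapsto HF$. Both preserve sequential colimits. In each case there is a natural map
\[ \Theta(T_nF)\to T_n(\Theta F) \]
under $\Theta F$. In the first case it is induced by the maps $I*GX\to G(I*X)$, which exist because $G$ is reduced. In the second it is the comparison map for the limit defining $T_n$.

Since $\Theta F\to T_n(\Theta F)$ is a $P_n$-equivalence, we obtain a natural retraction of $P_n\Theta(F)\to P_n\Theta(T_nF)$. Iterating and passing to the colimit gives a natural retraction of $P_n\Theta(F)\to P_n\Theta(P_nF)$. So for any map $e$, the map $P_n\Theta(e)$ is a retract of $P_n\Theta(P_ne)$. If $P_ne$ is an equivalence, then so is $P_n\Theta(e)$.
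\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:transport}]
We may replace the monoidal category by its full subcategory on the powers of $K$. The action on $\M^{\mathrm{op}}$ is encoded by an $\infty$-operad over the two-coloured operad $\mathcal{LM}$ of \cite[\S4.2.1]{HA}. A comodule structure on $N$ is an $\mathcal{LM}$-algebra in it whose algebra part is $K$ and whose module part is $N$. Any such algebra lies in the full suboperad spanned by $N$ and the powers of $K$.

The spaces of operations in this suboperad are those of the monoidal category, together with the spaces $\Map(N,K^m\odot N)$. By hypothesis $\Psi$ maps it by an equivalence over $\mathcal{LM}$ to the corresponding suboperad for $\Psi N$. The two spaces of algebras are therefore equivalent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC1} G.~Arone and M.~Ching, \emph{Operads and chain rules for the calculus of functors}, Ast\'erisque \textbf{338} (2011).

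\bibitem{AC2} G.~Arone and M.~Ching, \emph{A classification of Taylor towers of functors of spaces and spectra}, Adv. Math. \textbf{272} (2015), 471--552.

\bibitem{AK} G.~Arone and M.~Kankaanrinta, \emph{A functorial model for iterated Snaith splitting with applications to calculus of functors}, Stable and unstable homotopy, Fields Inst. Commun. \textbf{19}, Amer. Math. Soc., 1998, 1--30.

\bibitem{BB} M.~Blans and T.~Blom, \emph{On the chain rule in Goodwillie calculus}, arXiv:2410.20504.

\bibitem{ching} M.~Ching, \emph{A chain rule for Goodwillie derivatives of functors from spectra to spectra}, Trans. Amer. Math. Soc. \textbf{362} (2010), 399--426.

\bibitem{ching2} M.~Ching, \emph{Bar-cobar duality for operads in stable homotopy theory}, J. Topol. \textbf{5} (2012), 39--80.

\bibitem{glasman} S.~Glasman, \emph{Goodwillie calculus and Mackey functors}, arXiv:1610.03127.

\bibitem{goodwillie} T.~G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. \textbf{7} (2003), 645--711.

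\bibitem{heuts} G.~Heuts, \emph{Goodwillie approximations to higher categories}, Mem. Amer. Math. Soc. \textbf{272} (2021), no.~1333.

\bibitem{klein} J.~R. Klein, \emph{Moduli of suspension spectra}, Trans. Amer. Math. Soc. \textbf{357} (2005), 489--507.

\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{malin} C.~Malin, \emph{Unstable $1$-semiadditivity as classifying Goodwillie towers}, arXiv:2506.11245.

\bibitem{nervo} M.~Nervo, \emph{Metastable homotopy theory via Tate coalgebras}, arXiv:2609.31274.

\end{thebibliography}

\end{document}
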